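# Arrow systems and Volkov's recurrence conjecture for vertex-reinforced random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that vertex-reinforced random walk on $\mathbb Z$ with an arbitrary non-decreasing weight is either almost surely recurrent or almost surely confined to a finite set. For non-decreasing weights of order $k^\alpha$, this gives recurrence for every $\alpha<1$, as conjectured by Volkov in 2006. Recurrence was previously known only for $\alpha<1/2$. For $0<\alpha<1/2$ we also prove a strong law for the range and a limit shape for the local times, and we show that the conjecture is false without monotonicity. The main tool is the Holmes–Salisbury comparison of arrow systems, applied to walks with different starting points.

## 1. Introduction

Let $w:\{0,1,2,\dots\}\to(0,\infty)$. The vertex-reinforced random walk (VRRW) with weight $w$ starts at $X_0=0$ and satisfies
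$$
\mathbb P(X_{n+1}=X_n\pm1\mid\mathcal F_n)=\frac{w(Z_n(X_n\pm1))}{w(Z_n(X_n-1))+w(Z_n(X_n+1))},
$$
where $Z_n(x)=\#\{m\le n:X_m=x\}$ and $(\mathcal F_n)$ is the natural filtration. A path is *recurrent* if it visits every site infinitely often, *transient* if $|X_n|\to\infty$, and *localized* if it visits only finitely many sites.

### Previous results

For $w(k)=k+1$ the walk localizes [8], and it eventually visits exactly five sites [11]. Volkov [14] showed that it does not localize when $w$ is of order $k^\alpha$ with $\alpha<1$. He conjectured that it is then recurrent [14, Problem 3]. Progress on the conjecture has been limited to $\alpha<1/2$.

* Schapira [9] proved that if $w(k)\asymp(k+1)^\alpha$ with $\alpha<1/2$, the walk is either a.s. recurrent or a.s. transient. He did not assume monotonicity.
* Chen and Kozma [3] proved recurrence for increasing weights of order $k^\alpha$ with $\alpha<1/2$. They state that the case $\alpha\in[1/2,1)$ remains open.
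* Singh [10] proved recurrence for all non-decreasing weights with $w(k)=o(k^\alpha)$ for some $\alpha<1/2$. To my knowledge this is the strongest previous recurrence theorem.

Basdevant, Schapira and Singh [2] characterized localization within a class of regularly varying weights of index 1. In particular, for each $\beta\in(0,1)$, a non-decreasing weight equal to $k\exp(-(\log k)^\beta)$ for large $k$ gives a.s. localization. They conjectured recurrence for $w(k)\sim k\exp(-\log k/\log\log k)$.

### New results

**Theorem 1.** *For every non-decreasing weight, the VRRW is either a.s. recurrent or a.s. localized.*

**Theorem 2.** *Let $w$ be non-decreasing. Suppose that for every $\beta\in(0,1)$,*
$$
w(k)\le k\exp(-(\log k)^\beta)\quad\text{for infinitely many }k. \tag{1}
$$
*Then the VRRW is a.s. recurrent. In particular, this holds if $w(k)=O(k^\alpha)$ for some $\alpha<1$.*

Theorem 2 proves Volkov's conjecture for non-decreasing weights, and also the recurrence conjectured in [2]. By the examples from [2] above, "every $\beta$" cannot be replaced by any fixed $\beta<1$.

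For $\alpha<1/2$, where recurrence was known, we obtain exact asymptotics. Put
$$
S_n=\max_{m\le n}X_m,\qquad I_n=\min_{m\le n}X_m,\qquad D_n=\max(S_n,-I_n).
$$

**Theorem 3.** *Let $w$ be non-decreasing with $w(k)\sim\kappa k^\alpha$, where $\kappa>0$ and $0<\alpha<1/2$. Put $s=1/(1-2\alpha)$. There is a deterministic $c_w\in(0,\infty)$ such that, almost surely,*
$$
S_n\sim-I_n\sim c_w\,n^{(1-2\alpha)/(2-2\alpha)}
$$
*and*
$$
\sup_{x\in\mathbb Z}\left|\frac{D_n}{n}Z_n(x)-\frac{s+1}{2}\Big(1-\frac{|x|}{D_n}\Big)_+^{s}\right|\longrightarrow0 .
$$

The exponent agrees with the one found by Tóth [13] for edge reinforcement of order $k^{2\alpha}$.

Finally, a failure of monotonicity at a single value can destroy recurrence.

**Theorem 4.** *Fix $w(1)\le w(2)\le\cdots$ with $w(k)\sim\kappa k^\alpha$, where $\kappa>0$ and $0<\alpha<1/2$. If $w(0)$ is sufficiently large, the VRRW is a.s. transient.*

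Thus both alternatives in Schapira's zero–one law occur, and monotonicity cannot be dropped from Theorems 1 and 2.

### Method and credit

Holmes and Salisbury [5] record the successive departures of a walk from each site as a stack of arrows. They compare two walks at their $k$-th visits to a site rather than at equal times. An ordering of the stacks then orders the hitting times, even though the paths may cross.

We show that two VRRWs driven by the same noise, but started at different sites, generate ordered stacks. Consequently, unboundedness to the right is a translation-invariant event of an i.i.d. field. Ergodicity and reflection symmetry then give Theorem 1. The same ordering produces the constant in Theorem 3.

Lemmas 5 and 6 adapt Lemma 3.3 and Corollary 3.7 of [5]. Related monotone couplings for VRRW appear in [2, 12]. Arrow systems were used to prove a zero–one law for excited walks in [1], and monotonicity was combined with ergodicity for walks in dynamic environments in [7]. We also use the sums $Y^\pm$ of Tarrès [11], a version of Schapira's domino principle [9], and the resistance martingale of [3, 4]. The proofs are self-contained apart from Birkhoff's ergodic theorem and standard martingale theory [6].

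Throughout, $v(k)=1/w(k)$. "Steps up to time $n$" are the steps $X_m\to X_{m+1}$ with $m<n$. Multiplying $w$ by a constant does not change the walk.

## 2. Comparing starting points: proof of Theorem 1

In this section $w$ is non-decreasing. Then
$$
p(l,r)=\frac{w(r)}{w(l)+w(r)}
$$
is non-increasing in $l$ and non-decreasing in $r$.

Let $(U(x,k))_{x\in\mathbb Z,\,k\ge1}$ be i.i.d. uniform variables on $[0,1]$. For each $a\in\mathbb Z$ define a walk $X^a$ started at $a$, with local times $Z^a_n$, as follows. If time $n$ is its $k$-th visit to $x$, it steps right when
$$
U(x,k)\le p\big(Z^a_n(x-1),Z^a_n(x+1)\big),
$$
and left otherwise. Each walk reads each variable at most once, so $X^a-a$ is a VRRW.

Let $T^a(x,k)$ be the time of the $k$-th visit of $X^a$ to $x$. When it is finite, let $R^a(x,k)$ and $L^a(x,k)$ count the right and left steps among the first $k$ departures from $x$. Both counts are $0$ for $k=0$.

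Crossings of an edge alternate in direction. Hence, for any nearest-neighbour path from $a$ to $z$,
$$
\#\{\text{steps }x\to x+1\}-\#\{\text{steps }x+1\to x\}=\mathbf 1_{z>x}-\mathbf 1_{a>x}. \tag{2}
$$

Fix $a\le b$. In the next two lemmas, unprimed symbols refer to $X^a$ and primed symbols to $X^b$. Both lemmas hold for every realization of $U$.

**Lemma 5.** *Suppose $t=T(x,k)$ and $t'=T'(x,k)$ are finite. Then:*

*(i) $Z_t(x-1)\ge Z'_{t'}(x-1)$ and $Z_t(x+1)\le Z'_{t'}(x+1)$.*

*(ii) $R(x,k)\le R'(x,k)$, or equivalently $L(x,k)\ge L'(x,k)$.*

*Proof.* We use induction on $t$. We may thus apply (ii) to any pair $(y,j)$ with $T(y,j)<t$ and $T'(y,j)<\infty$. It holds trivially when $j=0$. Write
$$
l=Z_t(x-1),\quad r=Z_t(x+1),\quad l'=Z'_{t'}(x-1),\quad r'=Z'_{t'}(x+1).
$$

By (2) and the induction hypothesis at $(x,k-1)$,
$$
L(x+1,r)=R(x,k-1)+\mathbf 1_{a>x}\le R'(x,k-1)+\mathbf 1_{b>x}=L'(x+1,r').
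$$
Suppose $r>r'$. Since $X_t=x$, the $r$-th departure of $X$ from $x+1$ was to the left. Using the induction hypothesis at $(x+1,r')$, we get
$$
L(x+1,r)>L(x+1,r')\ge L'(x+1,r'),
$$
a contradiction. So $r\le r'$.

Similarly,
$$
R(x-1,l)=L(x,k-1)+\mathbf 1_{a<x}\ge L'(x,k-1)+\mathbf 1_{b<x}=R'(x-1,l').
$$
Suppose $l<l'$. The $l'$-th departure of $X'$ from $x-1$ was to the right. Using the induction hypothesis at $(x-1,l)$, we get
$$
R'(x-1,l')>R'(x-1,l)\ge R(x-1,l),
$$
again a contradiction. This proves (i).

It follows that $p(l,r)\le p(l',r')$. Both walks read $U(x,k)$. So if the $k$-th departure of $X$ from $x$ is to the right, so is that of $X'$. Together with (ii) at $(x,k-1)$, this proves (ii) at $(x,k)$. ∎

**Lemma 6.** *If $y>b$, then $T'(y,1)\le T(y,1)$.*

*Proof.* Assume $\tau=T(y,1)<\infty$. Let $n(x)$ count the visits of $X$ to $x$ strictly before $\tau$, so that $\sum_xn(x)=\tau$.

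Suppose $X'$ has not visited $y$ by time $\tau$. Since $\sum_xZ'_\tau(x)=\tau+1$, there is a first time $t\le\tau$ at which $Z'_t(x)>n(x)$ for some $x$. Then $X'_t=x<y$. Up to time $t$, the walk $X'$ has made exactly $n(x)$ departures from $x$, and some number $j\le n(x+1)$ from $x+1$.

Apply (2) to $X'$ at time $t$ and to $X$ at time $\tau$. With Lemma 5(ii), this gives
$$
\begin{aligned}
L'(x+1,j)&=R'(x,n(x))+\mathbf 1_{b>x}\ \ge\ R(x,n(x))+\mathbf 1_{a>x}\\
&=L(x+1,n(x+1))+1\ >\ L(x+1,j)\ \ge\ L'(x+1,j),
\end{aligned}
$$
a contradiction. ∎

**Proof of Theorem 1.** Let $A_a=\{\sup_nX^a_n=\infty\}$. Lemma 6 gives $A_0\subseteq A_1$.

Define the shift $(\theta U)(x,k)=U(x+1,k)$. It is measure-preserving and ergodic, because the columns $U(x,\cdot)$ are i.i.d. Since $X^1(U)=1+X^0(\theta U)$, we have $A_1=\theta^{-1}A_0$. Thus $A_0\subseteq\theta^{-1}A_0$, and these events have equal probability. So $A_0$ is invariant up to a null set, and $\mathbb P(A_0)\in\{0,1\}$.

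By reflection symmetry, $\mathbb P(\inf_nX^0_n=-\infty)=\mathbb P(A_0)$. If this common value is $0$, the walk is a.s. localized. If it is $1$, the walk is a.s. unbounded in both directions, so it visits every site infinitely often. ∎

## 3. A balance inequality and the proof of Theorem 2

From now on $X=X^0$. Define
$$
Y_n^\pm(x)=\sum_{m<n}v(Z_m(x\pm1))\,\mathbf 1\{X_m=x,\ X_{m+1}=x\pm1\},
$$
$$
C_x^\pm=\sup_{n\ge0}\big(Y^\pm_n(x)-2Y_n^\mp(x)\big)\ge0,\qquad C_x=C_x^++C_x^-.
$$
Then for all $n$ and $x$,
$$
Y_n^\pm(x)\le2Y_n^\mp(x)+C_x. \tag{3}
$$

**Lemma 7.** *Let $w\ge1$, not necessarily monotone. Almost surely, $\sum_{|x|\le d}C_x\le20(2d+1)$ for all large $d$. In particular, every $C_x$ is finite.*

*Proof.* Put $E_n(x)=\exp\big((Y_n^+(x)-2Y_n^-(x))/5\big)$. This process changes only at departures from $x$. Suppose the left and right weights at such a departure are $\lambda,\rho\ge1$. Since $e^u\le1+u+u^2$ for $|u|\le1$, the conditional mean of $E_{n+1}(x)/E_n(x)$ is
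$$
\frac{\rho e^{1/(5\rho)}+\lambda e^{-2/(5\lambda)}}{\lambda+\rho}\le1+\frac{\frac15+\frac1{25}-\frac25+\frac4{25}}{\lambda+\rho}=1.
$$

Take a finite set $F$ and numbers $c_x\ge0$. Stop each $E_n(x)$, $x\in F$, when it first exceeds $e^{c_x/5}$. At each step only the factor indexed by $X_n$ can change, so the product of the stopped processes is a non-negative supermartingale. Hence
$$
\mathbb P(C_x^+>c_x\text{ for all }x\in F)\le\prod_{x\in F}e^{-c_x/5}.
$$

Write $e^{C_x^+/10}=1+\int_0^\infty\frac1{10}e^{c/10}\mathbf 1\{C_x^+>c\}\,dc$ and expand the product over $x\in F$. Applying the last bound to each subset of $F$ gives
$$
\mathbb E\exp\Big(\tfrac1{10}\sum_{x\in F}C_x^+\Big)\le2^{|F|}.
$$
Therefore $\mathbb P(\sum_{x\in F}C_x^+>10|F|)\le(2/e)^{|F|}$. The same holds for $C^-$, and Borel–Cantelli finishes the proof. ∎

**Proof of Theorem 2.** The hypothesis is unchanged when $w$ is multiplied by a constant, so assume $w(0)=1$. By Theorem 1 and Lemma 7, it suffices to rule out a path that visits only $\ell<\infty$ sites and has $C:=\max_xC_x<\infty$. Fix such a path.

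*Choice of scale.* Choose $\beta\in(0,1)$ with $(1-\beta)(2\ell+1)<\beta$. Take a large $m$ with $w(m)\le me^{-h}$, where $h=(\log m)^\beta$. Put $\delta=h/(2\log m)$, which is at most $1/3$ for large $m$.

Let $B$ maximize $k^{1-\delta}/w(k)$ over $1\le k\le m$, and put $G=B/w(B)$. Then
$$
B\ge G\ge m^{1-\delta}/w(m)\ge e^{h/2}.
$$
Maximality also gives $v(k)\le GB^{-\delta}k^{\delta-1}$ for $1\le k\le B$. Hence
$$
\sum_{k=0}^{N-1}v(k)\le1+\frac G\delta\Big(\frac NB\Big)^\delta\qquad(0\le N\le B). \tag{4}
$$

*Propagation.* Let $n$ be the first time at which some site $x_0$ has local time $B$. At least $(B-1)/2$ departures from $x_0$ up to time $n$ go in one direction. The argument is symmetric, so suppose this direction is right.

Let $N_j$ count the steps $x_0+j\to x_0+j+1$ up to time $n$, and put $u_j=N_j/B\le1$. Then $u_0\ge1/4$ and $u_\ell=0$.

Consider $x=x_0+j+1$. It has at least $N_j-1$ left departures, and all local times are at most $B$. So $Y_n^-(x)\ge(N_j-1)/w(B)$. At the $i$-th right departure from $x$, the local time at $x+1$ is at least $i-1$. So $Y_n^+(x)\le\sum_{k<N_{j+1}}v(k)$. Now (3) and (4) give
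$$
u_j\le\frac2\delta\,u_{j+1}^{\delta}+\frac{C+3}{G}. \tag{5}
$$

Put $b_j=\delta^{-(2j+1)}$. By the choice of $\beta$, we have $b_\ell=o(h)$ as $m\to\infty$. We may therefore assume $(C+3)/G\le\frac12e^{-b_\ell}$.

We claim that $u_j\ge e^{-b_j}$ for $0\le j\le\ell$. This holds for $j=0$. If it holds for some $j<\ell$, then (5) gives
$$
u_{j+1}\ge\exp\Big(-\frac{b_j+\log(4/\delta)}{\delta}\Big)\ge e^{-2b_j/\delta}\ge e^{-b_{j+1}},
$$
because $\log(4/\delta)\le1/\delta\le b_j$. The claim contradicts $u_\ell=0$. ∎

## 4. Two estimates for $0<\alpha<1/2$

In this section we assume
$$
w(0)\ge1,\qquad1\le w(1)\le w(2)\le\cdots,\qquad w(k)\sim\kappa k^\alpha,\qquad0<\alpha<1/2.
$$
We allow $w(0)>w(1)$. Fix $H\ge1$ such that $k^\alpha/H\le w(k)\le Hk^\alpha$ for all $k\ge1$. "Edge $y$" means the edge $\{y,y+1\}$.

### Neighbouring local times

Given an integer $\Lambda$, call edge $y$ *good* if for all $n$,
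$$
Z_n(y+1)\le\Lambda(Z_n(y)+1)\quad\text{and}\quad Z_n(y)\le\Lambda(Z_n(y+1)+1).
$$

**Lemma 8.** *There is a $\Lambda$, depending only on $\alpha$ and $H$, such that a.s., for all large $d$, at least $d/2$ of the edges $0,\dots,d-1$ are good.*

*Proof.* Since $\alpha<1/2$, we can choose an integer $Q\ge4$ with
$$
Q^{1-\alpha}\ge1612H^2(Q+2)^\alpha.
$$
Put $\Lambda=Q+1$.

Suppose a site $u$ satisfies $C_{u+i}\le800(|i|+1)$ for all $i\in\mathbb Z$. Fix $n$ and count steps up to time $n$. Let $N_0$ be one plus the number of steps $u\to u-1$. For $j\ge1$, let $N_j$ be the number of steps $u+j-1\to u+j$.

For $j\ge1$, the site $u+j-1$ has at most $N_{j-1}+1$ left departures. Hence
$$
Y_n^-(u+j-1)\le1+H\sum_{i=1}^{N_{j-1}}i^{-\alpha}\le1+2HN_{j-1}^{1-\alpha}.
$$
Also $Z_n(u+j)\le N_j+N_{j+1}+2$. Discard the first right departure from $u+j-1$, which may involve $w(0)$. Then (3) gives
$$
\frac{N_j-1}{H(N_j+N_{j+1}+2)^\alpha}\le2+4HN_{j-1}^{1-\alpha}+800j. \tag{6}
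$$

Suppose $N_j\ge QN_{j-1}$ and $N_{j-1}\ge4^{j-1}$. Then $N_{j-1}^{1-\alpha}\ge j$, so the right side of (6) is at most $806H(N_j/Q)^{1-\alpha}$. Since $N_j\ge4$, it follows that
$$
(2N_j+N_{j+1})^\alpha\ge\frac{Q^{1-\alpha}}{1612H^2}N_j^\alpha\ge\big((Q+2)N_j\big)^\alpha.
$$
Thus $N_{j+1}\ge QN_j$. By induction, $N_1\ge QN_0$ would force $N_j\to\infty$, which is impossible at a finite time. Therefore $N_1<QN_0$, and
$$
Z_n(u)\le N_0+N_1\le\Lambda(Z_n(u-1)+1).
$$
The mirror argument gives $Z_n(u)\le\Lambda(Z_n(u+1)+1)$.

Applying this to $u=x$ and $u=x-1$ shows that edge $x-1$ is good whenever
$$
C_y\le400(|y-x|+1)\quad\text{for all }y. \tag{7}
$$

Let $d$ be large and $1\le x\le d$. For $|y|>2d$, Lemma 7 gives $C_y\le60|y|\le120|y-x|$, so such a $y$ does not violate (7). Each remaining $y$ violates (7) for at most $C_y/200$ values of $x$. By Lemma 7 again, (7) fails for at most $20(4d+1)/200\le d/2$ values of $x\in[1,d]$. ∎

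### Weighted crossings

Let $r_n(y)=v(Z_n(y))\,v(Z_n(y+1))\le1$ be the *resistance* of edge $y$. Define
$$
K_n(y)=\sum_{m<n}r_m(y)\,\mathbf 1\{X_m=y,\ X_{m+1}=y+1\}.
$$
Define $\bar K_n(y)$ in the same way using the steps $y+1\to y$, and put $J_n(y)=K_n(y)-\bar K_n(y)$.

The quantity $J_n(y)$ is an alternating sum. Its terms lie in $[0,1]$ and are non-increasing from the second term on. Hence $|J_n(y)|\le1$.

By the transition rule, $K_n(x)-\bar K_n(x-1)$ is a martingale for each $x$. So is
$$
M_n(z)=\sum_{x>z}\big(K_n(x)-\bar K_n(x-1)\big).
$$
Rearranging this finite sum gives
$$
K_n(z)=\sum_{y\ge z}J_n(y)-M_n(z). \tag{8}
$$

For $y\ge0$, let $q_k(y)\ge1$ be the local time at $y$ at the moment of the $k$-th visit to $y+1$. Consider a completed excursion from $y$ to its right. The local time at $y$ stays at some value $q$ until the return, while that at $y+1$ rises from some $i$ to some $j$. The excursion contributes $v(q)(v(i)-v(j))$ to $J_n(y)$. Summing over excursions, including a possible unfinished one, gives
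$$
J_n(y)=\sum_{k=1}^{Z_n(y+1)}v(q_k(y))\big(v(k-1)-v(k)\big)+r_n(y)\mathbf 1\{X_n>y\}\qquad(y\ge0). \tag{9}
$$
If edge $y$ is good, then whenever $q_k(y)$ is defined,
$$
k/\Lambda-1\le q_k(y)\le\Lambda(k+1). \tag{10}
$$

**Lemma 9.** *Almost surely, $D_n\to\infty$ and $\max_{m\le n}\sup_z|M_m(z)|=o(D_n)$.*

*Proof.* For $d\ge1$, let $\sigma=\sigma_d$ be the first time at which $|X|=d$. Up to time $\sigma$, the sum in (8) has absolute value at most $2d$. Optional stopping and monotone convergence therefore give
$$
\mathbb E\big[K_\sigma(z)-K_{m\wedge\sigma}(z)\mid\mathcal F_m\big]\le4d\qquad\text{for all }m.
$$
The increments of $K(z)$ are at most $1$. Apply Markov's inequality at the successive times when $K(z)$ reaches the levels $0,9d,18d,\dots$. This gives $\mathbb P(K_\sigma(z)\ge9dj)\le2^{-j}$. Thus, for each $p\ge1$,
$$
\|K_\sigma(z)\|_p=O(d)\quad\text{uniformly in }z. \tag{11}
$$

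The edge crossed at time $m$ has resistance at least $\max(w(0),w(m+1))^{-2}$. This is not summable in $m$, because $2\alpha<1$. On the other hand, (11) and $|J|\le1$ show that the total resistance crossed before $\sigma$ is a.s. finite. Hence $\sigma<\infty$ a.s., and $D_n\to\infty$.

Each increment of $M(z)$ is bounded in absolute value by the resistance just crossed. At the $i$-th crossing of an edge, one endpoint has local time at least $i/2$, so that resistance is at most $2Hi^{-\alpha}$. Treating the crossings with $i\le\sqrt d$ separately, we bound the quadratic variation by
$$
[M(z)]_\sigma\le2d^{3/2}+2Hd^{-\alpha/2}\sum_{y=-d}^{d-1}\big(2K_\sigma(y)+1\big).
$$
By (11), the right side has $L^p$ norm $O(d^{2-\alpha/2})$. The Burkholder–Davis–Gundy inequality now gives
$$
\mathbb E\max_{m\le\sigma}|M_m(z)|^{2p}=O(d^{2p-p\alpha/2}).
$$

For $m\le\sigma$, the supremum of $|M_m(z)|$ over $z$ is attained in $[-d,d]$. Taking $p=6/\alpha$ and summing over these $z$, we obtain
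$$
\mathbb E\Big(d^{-1}\max_{m\le\sigma_d}\sup_z|M_m(z)|\Big)^{2p}=O(d^{-2}).
$$
This is summable in $d$, so the quantity in parentheses tends to $0$ a.s. Take $d=D_n+1$ to finish. ∎

## 5. Proof of Theorem 3

Normalize $w(0)=1$. By Theorem 2, all the walks $X^a$ are a.s. recurrent. All asymptotic statements below hold almost surely.

**Step 1: an ergodic constant.** Let $q_k^a(y)$ be the local time of $X^a$ at $y$ at time $T^a(y+1,k)$. Define
$$
g^a(y)=\sum_{k\ge1}v(q_k^a(y))\big(v(k-1)-v(k)\big)\in[0,1].
$$
By Lemma 5(i), $g^a(y)$ is non-decreasing in $a$. Let $g^{-\infty}(y)$ be its limit as $a\to-\infty$, and put $\gamma=\mathbb E\,g^{-\infty}(0)$.

For $y\ge h\ge0$ we have
$$
g^{-\infty}(y)\le g^0(y)\le g^{y-h}(y).
$$
For fixed $h$, each of the two bounding sequences has the form $f(\theta^yU)$, so Birkhoff's theorem applies to it. Moreover $\mathbb E\,g^{-h}(0)\downarrow\gamma$ as $h\to\infty$. Hence
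$$
\sum_{y=0}^{d-1}g^0(y)=\gamma d+o(d). \tag{12}
$$
By (10), every good edge $y\ge0$ satisfies
$$
g^0(y)\ge\sum_{k\ge1}v(\Lambda(k+1))\big(v(k-1)-v(k)\big)>0.
$$
Lemma 8 therefore gives $\gamma>0$.

**Step 2: the profile of $K$.** For $k>Z_n(y+1)$ we have $q_k(y)\ge Z_n(y)$. So the terms of $g^0(y)$ with $k>Z_n(y+1)$ sum to at most $r_n(y)$. By (9), for $y\ge0$,
$$
J_n(y)\le g^0(y)+r_n(y),\qquad\text{and}\qquad J_n(y)\ge g^0(y)\ \text{ if }X_n>y. \tag{13}
$$
Also $J_n(y)=0$ for $y\ge S_n$.

Apply (8) at the hitting time of $S_n$. Since $K$ increases with time, (12), (13) and Lemma 9 give
$$
K_n(z)\ge\gamma(S_n-z)-o(D_n)\quad\text{uniformly in }0\le z\le S_n.
$$
Since $Z_n(z)\ge K_n(z)$ and $v(k)\to0$, this implies $\sum_{0\le y<S_n}r_n(y)=o(D_n)$. Now apply (8) at time $n$, using the upper bound in (13). We obtain
$$
K_n(z)=\gamma(S_n-z)_++o(D_n)\quad\text{uniformly in }z\ge0.
$$

By reflection, $\bar K_n(-z-1)=\gamma(-I_n-z)_++o(D_n)$ uniformly in $z\ge0$. Furthermore,
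$$
K_n(0)-\bar K_n(-1)=M_n(-1)-M_n(0)=o(D_n).
$$
Hence $S_n\sim-I_n\sim D_n$.

Put $t_m(y)=(D_m-|y|)_+$. Using $|K-\bar K|\le1$ and $D_n\uparrow\infty$, we conclude that
$$
\max_{m\le n}\sup_y|K_m(y)-\gamma t_m(y)|=o(D_n). \tag{14}
$$

**Step 3: from $K$ to local times.** Let $N_m(y)$ count the steps $y\to y+1$ up to time $m$. Then
$$
|Z_m(y)-N_m(y-1)-N_m(y)|\le2, \tag{15}
$$
$$
N_m(y)=\sum_{i<m}w(Z_i(y))\,w(Z_i(y+1))\big(K_{i+1}(y)-K_i(y)\big). \tag{16}
$$

Call a continuous non-decreasing function $\psi:[0,1]\to[0,\infty)$ an *upper profile* if
$$
Z_m(y)\le D_n^s\,\psi\big(t_m(y)/D_n\big)+o(D_n^s)
$$
uniformly in $y$ and $m\le n$. Define *lower profiles* by the reverse inequality.

Both kinds exist. Let $Z^*=\max_yZ_n(y)$. By (15), some edge has $N_n(y)\ge Z^*/2-1$. Then (14) gives $(Z^*/2-1)/w(Z^*)^2=O(D_n)$. Hence $Z^*=O(D_n^s)$, and a large constant is an upper profile.

In the other direction, at the $i$-th step $y\to y+1$ both endpoints have local time at least $i-1$. So for some constant $c$,
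$$
K_m(y)\le\sum_{i=0}^{N_m(y)-1}v(i)^2\le c\,Z_m(y)^{1-2\alpha}.
$$
By (14), $u\mapsto\lambda u^s$ is a lower profile for some $\lambda>0$.

We now show that the operator
$$
(\mathcal T\psi)(u)=2\gamma\kappa^2\int_0^u\psi(t)^{2\alpha}\,dt
$$
preserves both classes. Since $Z^*=O(D_n^s)$, we have
$$
w(Z_i(y))=\kappa Z_i(y)^\alpha+o(D_n^{\alpha s})
$$
uniformly in $y$ and $i\le n$. Also $|t_i(y+1)-t_i(y)|\le1$, $\sup_yK_n(y)=O(D_n)$, and $2\alpha s+1=s$. If $\psi$ is an upper profile, (16) therefore gives
$$
N_m(y)\le\kappa^2D_n^{2\alpha s}\sum_{i<m}\psi\big(t_i(y)/D_n\big)^{2\alpha}\big(K_{i+1}(y)-K_i(y)\big)+o(D_n^s).
$$

The coefficients in this sum are bounded and monotone in $i$. By summation by parts and (14), replacing $K_i(y)$ with $\gamma t_i(y)$ changes the sum by $o(D_n)$. The sequence $t_i(y)$ starts at $0$ and has increments $0$ or $1$, so the resulting sum is a Riemann sum. Thus, uniformly in $y$ and $m\le n$,
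$$
N_m(y)\le\gamma\kappa^2D_n^s\int_0^{t_m(y)/D_n}\psi(t)^{2\alpha}\,dt+o(D_n^s).
$$
By (15), $\mathcal T\psi$ is an upper profile. The same argument with the inequalities reversed applies to lower profiles.

For $\lambda>0$ and $b\ge0$,
$$
\mathcal T(\lambda u^b)=\frac{2\gamma\kappa^2\lambda^{2\alpha}}{1+2\alpha b}\,u^{1+2\alpha b}.
$$
Since $2\alpha<1$, under iteration the exponent tends to $s$ and the coefficient tends to $\lambda_*=(2\gamma\kappa^2/s)^s$. The iterates of our upper and lower profiles thus both converge uniformly on $[0,1]$ to $\lambda_*u^s$. Consequently,
$$
\sup_y\big|Z_n(y)-\lambda_*(D_n-|y|)_+^s\big|=o(D_n^s).
$$
Summing over $|y|\le D_n$ gives $n\sim2\lambda_*D_n^{s+1}/(s+1)$. Since $1/(s+1)=(1-2\alpha)/(2-2\alpha)$, both assertions follow, with
$$
c_w=\Big(\frac{s+1}{2\lambda_*}\Big)^{1/(s+1)}.\qquad∎
$$

## 6. Proof of Theorem 4

Normalize $w(1)=1$ and take $w(0)\ge1$, so that Section 4 applies. Choose an integer $k_0\ge2\Lambda$ such that $v(j)\le v(2\Lambda)/2$ for all integers $j\ge k_0/\Lambda-1$. Put
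$$
\eta=\tfrac12v(2\Lambda)\,v(k_0).
$$
This constant does not depend on $w(0)$. We prove transience whenever $w(0)\ge4/\eta$.

Fix $z\ge0$ and consider a time $n$ with $|X_n|\le z$. For an edge $y$ with $z\le y<S_n$, put $a_k=v(q_k(y))$ for $1\le k\le Z_n(y+1)$, and $a_k=0$ for larger $k$. The $q_k(y)$ are non-decreasing and at least $1$, so $1\ge a_1\ge a_2\ge\cdots$.

Since $X_n\le y$, summation by parts in (9) gives
$$
J_n(y)=a_1v(0)-\sum_{k\ge1}(a_k-a_{k+1})v(k)\le\frac\eta4-(a_1-a_{k_0+1})\,v(k_0).
$$
In particular, $J_n(y)\le\eta/4$. If edge $y$ is good, (10) gives $a_1\ge v(2\Lambda)$ and $a_{k_0+1}\le v(2\Lambda)/2$. In that case $J_n(y)\le\eta/4-\eta$.

Suppose $D_n=S_n$ and $n$ is large. By Lemma 8, at least $D_n/2-z$ of these edges are good. Then (8) and Lemma 9 give
$$
0\le K_n(z)\le\frac\eta4D_n-\eta\Big(\frac{D_n}2-z\Big)+o(D_n)=-\frac\eta4D_n+\eta z+o(D_n).
$$
This is impossible for large $n$, because $D_n\to\infty$. The reflected argument excludes the case $D_n=-I_n$.

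Hence, almost surely, $|X_n|\le z$ for only finitely many $n$. Since $z$ was arbitrary, $|X_n|\to\infty$ almost surely. ∎
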